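\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar{\partial}}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\supp}{supp}

\title{Finsler metrics and complements of submanifolds\\ with ample normal bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\parskip=6pt
\maketitle

\begin{abstract}
Let $Y$ be a submanifold of codimension $r$ with ample normal bundle in a compact complex manifold $X$. We prove that every coherent analytic sheaf on $X\setminus Y$ has finite dimensional cohomology in degrees at least $r$. When $X$ is projective, we prove that algebraic and analytic cohomology agree in these degrees. The expected route to such statements went through the conjectures of Griffiths, Kobayashi, and Hartshorne--Schneider, which have recently been disproved. We show that the Hartshorne--Schneider conjecture becomes true after adding $2r-2$ real variables, and that the Andreotti--Grauert finiteness theorem holds for this stable form of convexity. The same notion characterizes ample vector bundles.
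\end{abstract}

\section{Introduction}

Let $E$ be a holomorphic vector bundle over a compact complex manifold, and let $P(E)$ be the bundle of lines in $E$. The bundle $E$ is ample if $O_{P(E^*)}(1)$ is ample \cite{Har66}. By Kobayashi \cite{Kob75}, this means that $E^*$ has a Finsler metric which is strongly plurisubharmonic off the zero section. Kobayashi asked whether $E$ itself must then have a positively curved Finsler metric, and Griffiths \cite{Gri69} had asked for a Hermitian one. By the work of Sommese \cite{Som78b}, Demailly \cite{Dem99}, and Wu \cite{Wu21}, $E$ is Kobayashi positive exactly when the metric on $E^*$ can be chosen \emph{convex}. Both questions have now been answered in the negative, Griffiths' by Du and Xie \cite{DX26} and Kobayashi's by Liu and Wan \cite{LW26}.

One of the main uses intended for these metrics concerns a submanifold $Y$ of codimension $r$ with ample normal bundle $N$ in a compact complex manifold $X$. For projective $X$, Hartshorne \cite{Har68} proved that algebraic coherent sheaves on $X\setminus Y$ have finite dimensional cohomology in degrees $i\geq r$. The study of the analytic cohomology of such complements, and of its relation with the algebraic one, goes back to Griffiths \cite{Gri66} and Hartshorne \cite[Chapter VI]{Har70}.

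Recall that an $n$-dimensional complex manifold is $q$-convex if it has a smooth exhaustion whose Levi form has at least $n-q+1$ positive eigenvalues outside a compact set. On such a manifold, coherent cohomology is finite dimensional in degrees $i\geq q$, by Andreotti and Grauert \cite{AG62}. The Hartshorne--Schneider conjecture predicted that $X\setminus Y$ is $r$-convex. Schneider \cite{Sch73} proved it when $N$ is Griffiths positive, and a convex plurisubharmonic Finsler metric on $N^*$ is also enough (see \cite{Som78b} and \cite[Section 4]{Dem99}). However, Liu and Wan \cite{LW26} found a surface with ample normal bundle in a projective fourfold whose complement is not $2$-convex.

It remained to decide whether the cohomological statements fail together with the convexity. We show that they hold in general.

\begin{theorem}\label{thm finite}
Let $X$ be a compact complex manifold and $Y\subset X$ a closed submanifold of codimension $r\geq 1$ with ample normal bundle. For every coherent analytic sheaf $\mathcal F$ on $X\setminus Y$,
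$$\dim H^i(X\setminus Y,\mathcal F)<\infty \quad\text{for } i\geq r.$$
\end{theorem}

The manifold $X$ need not be K\"ahler, and $\mathcal F$ need not extend across $Y$.

\begin{theorem}\label{thm gaga}
Suppose moreover that $X$ is projective. For every algebraic coherent sheaf $\mathcal F$ on $X\setminus Y$, the natural map
$$H^i(X\setminus Y,\mathcal F)\longrightarrow H^i\big((X\setminus Y)^{\mathrm{an}},\mathcal F^{\mathrm{an}}\big)$$
is an isomorphism for $i\geq r$.
\end{theorem}

Both theorems fail in degree $r-1$, already for the structure sheaf and a linear subspace of projective space. As far as we know, they were previously available only under additional hypotheses, such as curvature conditions on $N$.

The idea of the proof is the following. Let $F$ be a plurisubharmonic Finsler metric on $N^*$. The dual metric of a vector $v\in N$ is the reciprocal of the minimum of $F$ on the affine hyperplane $\{\xi:\xi(v)=1\}$. When $F$ is not convex, this minimum can be attained at several points, and the curvature information is lost. We therefore keep $\xi$ as a variable. This gives a bundle $T$ with fiber $\mathbb R^{2r-2}$ over a punctured neighborhood of $Y$, and a function $\psi$ on $T$. In general there is no reason for $T$ to have a global complex structure compatible with that of $X$. But near each point it has one in which $\psi$ is strongly plurisubharmonic, and this is enough for the method of Andreotti and Grauert. We call a manifold with such data \emph{stably $r$-convex} (Definition \ref{def convex}). Every $r$-convex manifold is stably $r$-convex. Theorem \ref{thm finite} is the combination of the two parts of the next result.

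\begin{theorem}\label{thm stable}
\begin{enumerate}[(a)]
\item For $X$ and $Y$ as in Theorem \ref{thm finite}, the complement $X\setminus Y$ is stably $r$-convex.
\item If $U$ is stably $q$-convex and $\mathcal F$ is a coherent analytic sheaf on $U$, then $H^i(U,\mathcal F)$ is finite dimensional for $i\geq q$.
\end{enumerate}
\end{theorem}

By the example of Liu and Wan, the word ``stably'' cannot be removed from (a). We also obtain a metric characterization of ampleness on $P(E)$, which is the side where Kobayashi asked for one. Stable positivity of line bundles is defined in Definition \ref{def positive}.

\begin{corollary}\label{cor}
Let $E$ be a holomorphic vector bundle of rank $r$ over a projective manifold $Y$, and view $Y$ as the zero section in $X=P(E\oplus O)$. The following are equivalent.
\begin{enumerate}[(1)]
\item $E$ is ample.
\item $O_{P(E)}(-1)$ is stably $(r-1)$-positive.
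\item $X\setminus Y$ is stably $r$-convex.
\item $\dim H^i(X\setminus Y,\mathcal F)<\infty$ for all coherent analytic sheaves $\mathcal F$ on $X\setminus Y$ and all $i\geq r$.
\end{enumerate}
\end{corollary}

Several ingredients have earlier sources. When $Y$ is the zero locus of a section $s$ of an ample bundle on $X$, the affine bundle $\{\xi:\xi(s)=1\}$ exists globally and is an affine variety; Sommese \cite{Som78a} used it to prove his Lefschetz theorem. Replacing a multivalued function by a function of extra variables is the method of generating functions in symplectic geometry (see \cite{Vit92}). The use of the exceptional divisor follows Ottem \cite{Ott12}. The bumps in Section \ref{sec finite} follow \cite{AG62}, and the expansions in powers of a fiber coordinate in Section \ref{sec gaga} follow Grauert \cite{Gra62}. The new point is that the extra variables need to be holomorphic only locally, with no compatibility between the local choices.

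Stable convexity is introduced in Section \ref{sec stable}, where it is also constructed from a Finsler metric. Theorems \ref{thm finite} and \ref{thm stable} are proved in Section \ref{sec finite}, and Theorem \ref{thm gaga} in Section \ref{sec gaga}. The last section contains the proof of Corollary \ref{cor}.

\section{Stable convexity}\label{sec stable}

An exhaustion of a space is a continuous function whose sublevel sets $\{\psi\leq c\}$ are compact. We write $\Delta_R=\{t\in\C:|t|<R\}$.

\subsection{Stably convex manifolds}

Let $p:T\to V$ be a smooth real vector bundle of rank $2q-2$ over a complex manifold, with $q\geq1$. An \emph{adapted chart} is an open subset of $T$ together with a complex structure, compatible with the smooth structure, for which $p$ is holomorphic. For a smooth function $\psi$ on $T$, let $\Crit\psi$ be the set of points where the differential of $\psi$ along the fibers of $p$ vanishes. If $q=1$, then $\Crit\psi=T$.

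\begin{lemma}\label{lem regular}
Every point $\tau\notin\Crit\psi$ lies in an adapted chart in which $\psi$ is strongly plurisubharmonic.
\end{lemma}

\begin{proof}
Let $z$ be holomorphic coordinates centered at $p(\tau)$. Complete $z$ and $y_1=\psi-\psi(\tau)$ to smooth coordinates $(z,y_1,\dots,y_{2q-2})$ centered at $\tau$. By the inverse function theorem, the equations
$$y_1=\operatorname{Re}w_1+|z|^2+|w|^2,\qquad y_2=\operatorname{Im}w_1,\qquad y_{2k-1}+\sqrt{-1}\,y_{2k}=w_k\quad (2\leq k\leq q-1)$$
define smooth coordinates $(z,w)$ near $\tau$. Declare them to be holomorphic.
\end{proof}

For the proof of Theorem \ref{thm gaga} we need one holomorphic parameter, so we include it in the definition.

\begin{definition}\label{def convex}
Let $U$ be a complex manifold and $f:U\to\Delta_2$ a holomorphic function. The pair $(U,f)$ is \emph{stably $q$-convex} if there are a closed set $K\subset U$ with $f:K\to\Delta_2$ proper, a smooth real vector bundle $p:T\to U\setminus K$ of rank $2q-2$, and a smooth function $\psi:T\to\mathbb R$ such that
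\begin{enumerate}[(1)]
\item if $\Sigma$ is closed in $U$, disjoint from $K$, and $\sup_\Sigma|f|<2$, then $\psi$ is an exhaustion of $p^{-1}(\Sigma)$;
\item the map $p:\Crit\psi\to U\setminus K$ is proper;
\item every point of $\Crit\psi$ lies in an adapted chart in which $\psi$ is strongly plurisubharmonic.
\end{enumerate}
The manifold $U$ is \emph{stably $q$-convex} if $(U,0)$ is. In this case $K$ is compact.
\end{definition}

The set $K$ may be enlarged to any closed set on which $f$ is proper.

\begin{remark}
A $q$-convex manifold of dimension $n\geq q$ is stably $q$-convex. Indeed, let $\varphi$ be an exhaustion as in the introduction, let $T$ be trivial with fiber coordinate $y\in\C^{q-1}$, and put $\psi=\varphi+|y|^2$. Then $\Crit\psi=\{y=0\}$. Choose local coordinates $z=(z',z'')\in\C^{q-1}\times\C^{n-q+1}$ such that the Levi form of $\varphi$ is positive in the $z''$ directions. Declare $z$ and $w=y-\Lambda\bar z'$ to be holomorphic. Then $|y|^2-|w|^2-\Lambda^2|z'|^2$ is pluriharmonic, so $\psi$ is strongly plurisubharmonic near the origin for large $\Lambda>0$.
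\end{remark}

\subsection{Stably positive line bundles}

We write $\omega_h$ for the real curvature form of a Hermitian line bundle $(L,h)$. Thus $\omega_h=-\ddb\log|s|_h^2$ for a nonvanishing holomorphic section $s$.

\begin{definition}\label{def positive}
A holomorphic line bundle $L$ over a complex manifold $D$ is \emph{stably $k$-positive} if there are a holomorphic affine bundle $a:J\to D$ of rank $k$, a Hermitian metric $h$ on $L$, and a smooth function $u:J\to\mathbb R$ such that
\begin{enumerate}[(1)]
\item over each compact subset of $D$, the function $u$ is an exhaustion and $\Crit u$ is compact;
\item $\ddb u+a^*\omega_h$ is positive on $J$.
\end{enumerate}
\end{definition}

The metric $h$ can be prescribed, since a change of $h$ is absorbed in $u$. If $L\to D$ is stably $k$-positive and $L'\to D'$ is stably $k'$-positive, then $L\boxtimes L'$ is stably $(k+k')$-positive: use $J\times J'$ and $u+u'$.

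\begin{lemma}\label{lem finsler}
If $E$ is an ample vector bundle of rank $r$ over a compact complex manifold $Y$, then $O_{P(E)}(-1)$ is stably $(r-1)$-positive.
\end{lemma}

\begin{proof}
A positively curved metric on $O_{P(E^*)}(1)$ gives a Finsler metric $F$ on $E^*$ such that, with $G=F^2$, the form $\ddb\log G$ descends to a positive form $\theta_G$ on $P(E^*)$. Let $H$ be the squared norm of any Hermitian metric on $E$. Then $\ddb\log H$ descends to a form $\theta_H$ on $P(E)$ which is positive on the fibers. The metric induced by $H$ on $O_{P(E)}(-1)$ has curvature $-\theta_H$.

Let $Q=P(E)\times_YP(E^*)$, let $I\subset Q$ be the incidence divisor $\{\xi(v)=0\}$, and put $J=Q\setminus I$. The projection $a:J\to P(E)$ is an affine bundle of rank $r-1$. For $\varepsilon>0$ define
\begin{equation}\label{u}
u([v],[\xi])=(1+\varepsilon)\log\frac{G(\xi)H(v)}{|\xi(v)|^2}.
\end{equation}
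Then
$$\ddb u-a^*\theta_H=(1+\varepsilon)\theta_G+\varepsilon\theta_H.$$
On the compact manifold $Q$, the form $\theta_G$ is semipositive, and its kernel is the tangent space to the fibers of $Q\to P(E^*)$. The form $\theta_H$ is positive on this kernel. Hence the right hand side is positive for small $\varepsilon$.

Near a point of $I$, the function $u$ is the sum of a smooth function on $Q$ and $-(1+\varepsilon)\log|\zeta|^2$. Here $\zeta$ is a local equation of $I$, and it is one of the coordinates along the fibers of $Q\to P(E)$. So $u$ and the norm of its differential along these fibers both tend to infinity at $I$. This proves (1).
\end{proof}

For $\varepsilon=0$, the minimum of $u$ on the fiber over $[v]$ is $\log\big(H(v)/F^*(v)^2\big)$, where $F^*$ is the dual Finsler metric. If $F$ is strongly convex, this minimum is the only critical point on the fiber, and $F^*$ is the Kobayashi positive metric considered in \cite{Wu21}. In general we keep all the critical points.

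\begin{proposition}\label{prop divisor}
Let $M$ be a complex manifold with a proper holomorphic function $f:M\to\C$. Let $D\subset M$ be a smooth divisor whose normal bundle is stably $(q-1)$-positive. Then $\big(f^{-1}(\Delta_2)\setminus D,\,f\big)$ is stably $q$-convex. In particular, if $M$ is compact, then $M\setminus D$ is stably $q$-convex.
\end{proposition}

\begin{proof}
Let $s$ be the canonical section of $O(D)$ and $h$ a Hermitian metric on $O(D)$. Take $a:J\to D$ and $u$ as in Definition \ref{def positive} for the metric $h|_D$. Let $\varrho:M'\to D$ be a smooth retraction of an open neighborhood of $D$, and let $p:T\to M'$ be the pull-back of $J$ by $\varrho$. The choice of a smooth section makes $T$ a real vector bundle. Let $\tilde u$ be the pull-back of $u$ to $T$, and put
$$\psi=\tilde u-\log|s|_h^2+C|s|_h^2\qquad\text{over }M'\setminus D.$$

A holomorphic trivialization of $J$ over an open set $D_\alpha\subset D$ identifies the part of $T$ over $\varrho^{-1}(D_\alpha)$ with $\varrho^{-1}(D_\alpha)\times\C^{q-1}$. This is an adapted chart. In it, $p^{-1}(D)=J$ is a complex hypersurface carrying its original complex structure, and $\ddb\psi$ is the restriction of the form
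\begin{equation}\label{levi}
\ddb\tilde u+p^*\omega_h+C\,p^*\ddb|s|_h^2,
\end{equation}
which is smooth across $J$. At a point of $J$, the sum of the first two terms is positive on the tangent space of $J$. The last term is semipositive, with exactly this tangent space as kernel. So (\ref{levi}) is positive at that point for large $C$.

The set $M_2=\{|f|\leq2\}$ is compact, and so is the part of $\Crit u$ over $D\cap M_2$. Cover this part by finitely many compact sets, each in one of the above charts. Fix $C$ so that (\ref{levi}) is positive on each of them, hence on a neighborhood in the corresponding chart. The set $\Crit\tilde u$ is the preimage of $\Crit u$, so it is proper over $M'$. Thus for small $\delta>0$ the set $M_2\cap\{|s|_h\leq\delta\}$ lies in $M'$, and every point of $\Crit\tilde u$ over it lies in one of these neighborhoods.

Take $K=f^{-1}(\Delta_2)\cap\{|s|_h\geq\delta\}$. Since $\psi-\tilde u$ is constant on the fibers, conditions (2) and (3) of Definition \ref{def convex} hold. Over $M_2\cap\{|s|_h\leq\delta\}$ the function $\tilde u$ is an exhaustion, and in particular is bounded below. So an upper bound on $\psi$ gives a positive lower bound on $|s|_h$ and an upper bound on $\tilde u$. This proves (1).
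\end{proof}

\section{Proofs of Theorems \ref{thm finite} and \ref{thm stable}}\label{sec finite}

\begin{proof}[Proof of Theorem \ref{thm stable}(a)]
The complement $X\setminus Y$ is the complement of the exceptional divisor $P(N)$ in the blow-up of $X$ along $Y$. The normal bundle of this divisor is $O_{P(N)}(-1)$. Apply Lemma \ref{lem finsler} and Proposition \ref{prop divisor}.
\end{proof}

It remains to prove part (b). We use the following standard results.
\begin{enumerate}[({F}1)]
\item If $\mu,\kappa$ are continuous linear maps between two Fr\'echet spaces, with $\mu$ surjective and $\kappa$ compact, then $\mu-\kappa$ has closed range of finite codimension (Schwartz; see \cite[Chapter IX]{Dem12}).
\item An inverse sequence of Fr\'echet spaces whose transition maps are continuous with dense image has $\varprojlim^1=0$ (Mittag-Leffler; see \cite[0.13.2]{EGA}).
\item If $p:\Omega\to V$ is a surjective smooth submersion with contractible fibers, then $H^\bullet(V,\mathcal F)\simeq H^\bullet(\Omega,p^{-1}\mathcal F)$ for every abelian sheaf $\mathcal F$ \cite[3.3.9, 3.3.10]{KS90}.
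\item The ring of germs of smooth functions is flat over the ring of germs of real analytic functions. A module of smooth vector valued functions generated by finitely many real analytic ones is closed \cite[Chapter VI]{Mal66}.
\end{enumerate}

Throughout this section, $(U,f)$ is stably $q$-convex with data $K,T,\psi$, and $\mathcal F$ is a coherent analytic sheaf on $U$. We regard functions on $U$ also as functions on $T$.

\subsection{The local statement}

The sheaf $p^{-1}\mathcal F$ does not depend on any complex structure on $T$, and it has a resolution with the same property. Let $\mathcal E^\bullet$ be the sheaf of smooth complex forms on $T$, modulo the ideal generated by pull-backs of $(1,0)$-forms on $U$. In coordinates $z$ on $U$ and $y$ on the fibers, $\mathcal E^\bullet$ consists of forms in $d\bar z$ and $dy$, with differential $\bar\partial_z+d_y$. By the lemmas of Poincar\'e and Dolbeault, it is a resolution of $p^{-1}O_U$.

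By (F4), $\mathcal E^\bullet\otimes_{p^{-1}O_U}p^{-1}\mathcal F$ is a fine resolution of $p^{-1}\mathcal F$, and local presentations of $\mathcal F$ give Fr\'echet topologies on its spaces of sections. Let $A^\bullet(\Omega)$ be its complex of sections over an open set $\Omega\subset T$. For open $V\subset U$, let $A^\bullet(V)$ be the Dolbeault complex of $\mathcal F$, defined in the same way. Pull-back by $p$ and by the zero section $\sigma$ are continuous morphisms of complexes. We denote cocycles by $Z^j$.

\begin{lemma}\label{lem local}
Let $B$ be a coordinate ball in an adapted chart, and let $\rho'\leq\rho$ be continuous plurisubharmonic functions on $B$. Put $B'=\{\rho<0\}$ and $B''=\{\rho'<0\}$, so $B'\subset B''$. Then $A^\bullet(B')$ and $A^\bullet(B'')$ have no cohomology in degrees $j\geq q$, and the restriction
$$Z^{q-1}(A^\bullet(B''))\to Z^{q-1}(A^\bullet(B'))$$
has dense image.
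\end{lemma}

\begin{proof}
On $B$ the map $p$ is a holomorphic submersion with fibers of dimension $q-1$. The holomorphic relative de Rham complex with coefficients in $p^*\mathcal F$ is a resolution of $p^{-1}\mathcal F$ by coherent sheaves placed in degrees $0,\dots,q-1$. It maps naturally into the fine resolution above. The sets $B'$ and $B''$ are Stein and Runge in $B$ \cite[Section 4.3]{Hor90}. By Cartan's Theorem B, both resolutions compute the cohomology of $p^{-1}\mathcal F$ on these sets. This proves the vanishing.

It also shows that a cocycle in $A^{q-1}(B')$ has the form $\eta+db$, where $\eta$ is a holomorphic relative form of top degree. By the Runge theorem for coherent sheaves \cite[Section 7.2]{Hor90}, $\eta$ is a limit of such forms on $B''$, and these are automatically closed. The form $b$ is a limit of forms with compact support in $B'$, which extend by zero.
\end{proof}

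\subsection{An exhaustion by bumps}\label{subsec bumps}

The bundle $T$ is not defined over $K$, so we attach a neighborhood of $K$ by hand. Choose a closed neighborhood $K_1$ of $K$ and an open neighborhood $U_0$ of $K_1$, with $f$ proper on $\overline{U_0}$. Choose a smooth $\lambda:U\to[0,1]$ equal to $0$ near $K_1$ and to $1$ near $U\setminus U_0$. Put
$$U^1=\{|f|<1\},\qquad V_0=U^1\cap U_0,\qquad V_1=U^1\setminus K_1,$$
so that $U^1=V_0\cup V_1$. The set $\Gamma=(\overline{U_0}\setminus\operatorname{int}K_1)\cap\{|f|\leq1\}$ is a compact subset of $U\setminus K$. After subtracting a constant from $\psi$, we may assume that
\begin{equation}\label{normal}
\psi<0\quad\text{on }\sigma(\Gamma)\text{ and on }\Crit\psi\cap p^{-1}(\Gamma).
\end{equation}
For $c\geq0$ define
$$\Omega_c=\{\tau\in p^{-1}(V_1):\psi(\tau)<c\lambda(\tau)\},\qquad\Omega_\infty=\bigcup_c\Omega_c.$$
Where $\lambda>0$, the fiber of $\Omega_\infty\to V_1$ is the whole fiber of $T$. Where $\lambda=0$, it is a sublevel set of an exhaustion of that fiber, at a level above all critical values by (\ref{normal}). So all the fibers are contractible.

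For an open set $\Omega$ with $\Omega_0\subset\Omega\subset\Omega_\infty$, define a complex of Fr\'echet spaces by
\begin{gather*}
C^j(\Omega)=A^j(V_0)\oplus A^j(\Omega)\oplus A^{j-1}(V_0\cap V_1),\\
d(\alpha,\beta,\gamma)=(d\alpha,\ d\beta,\ \alpha-\sigma^*\beta-d\gamma).
\end{gather*}
This makes sense because $\sigma(V_0\cap V_1)\subset\Omega_0$. For open $V\supset V_0\cup p(\Omega)$, there is a morphism
$$\iota:A^\bullet(V)\to C^\bullet(\Omega),\qquad\iota(\alpha)=(\alpha,p^*\alpha,0).$$
By (F3) and the Mayer--Vietoris sequence of $\{V_0,V_1\}$, it induces an isomorphism
\begin{equation}\label{total}
H^j(U^1,\mathcal F)\simeq H^j(C^\bullet(\Omega_\infty))\quad\text{for all }j.
\end{equation}

\begin{lemma}\label{lem chain}
There are open sets $\Omega_0=S_0\subset S_1\subset\cdots$ with union $\Omega_\infty$, each contained in some $\Omega_c$, with the following property. For each $l\geq1$ there is a coordinate ball $B_l$ in an adapted chart such that the sets
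$$B_l'=S_{l-1}\cap B_l,\qquad B_l''=S_l\cap B_l$$
are as in Lemma \ref{lem local}, and $S_l=S_{l-1}\cup B_l''$.
\end{lemma}

\begin{proof}
Fix $c\geq0$. It suffices to find $\varepsilon>0$ such that $\Omega_{c_2}$ is obtained from $\Omega_{c_1}$ by finitely many such steps whenever $0\leq c_1<c_2$ lie in $[c-\varepsilon,c+\varepsilon]$. Compactness of the intervals $[m,m+1]$ then gives the whole sequence.

Let $\Sigma=\supp\lambda\cap\{|f|\leq1\}$. By Definition \ref{def convex}(1), the sets
$$\Sigma_\varepsilon=\{\tau\in p^{-1}(\Sigma):(c-\varepsilon)\lambda\leq\psi\leq(c+\varepsilon)\lambda\}\qquad(\varepsilon\geq0)$$
are compact, and they decrease to $\Sigma_0$ as $\varepsilon\to0$.

We claim that each $\tau\in\Sigma_0$ lies in an adapted chart in which $\psi-c\lambda$ is strongly plurisubharmonic. If $p(\tau)\in U_0$, then $p(\tau)\in\Gamma$ and $\psi(\tau)\geq0$. So $\tau\notin\Crit\psi=\Crit(\psi-c\lambda)$ by (\ref{normal}), and Lemma \ref{lem regular} applies. Otherwise $\lambda=1$ near $p(\tau)$, and we use Definition \ref{def convex}(3) or Lemma \ref{lem regular}.

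Cover $\Sigma_0$ by coordinate balls $B_1,\dots,B_m$, each relatively compact in such a chart and lying over $U\setminus K_1$. Choose smooth $\chi_l\geq0$ with compact support in $B_l$ such that $\sum\chi_l\leq1$, with equality near $\Sigma_0$. Put
$$\rho_l=\psi-c_1\lambda-(c_2-c_1)\lambda(\chi_1+\dots+\chi_l),\qquad0\leq l\leq m.$$
For small $\varepsilon$, we have $\sum\chi_l=1$ on $\Sigma_\varepsilon$. Also, every $\rho_l$ is plurisubharmonic on each of the balls, since it is $C^2$-close to $\psi-c\lambda$ there.

The sets $\{\rho_l<0\}\cap p^{-1}(V_1)$ increase from $\Omega_{c_1}$ to $\Omega_{c_2}$, because $\Omega_{c_2}\setminus\Omega_{c_1}\subset\Sigma_\varepsilon$. The $l$-th step changes the set only inside $B_l$. In $B_l$, the old and new sets are defined by the plurisubharmonic functions $\max(\rho_{l-1},|f|^2-1)$ and $\max(\rho_l,|f|^2-1)$.
\end{proof}

For each $l\geq1$ there is an exact sequence of complexes
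\begin{equation}\label{mv}
0\to C^\bullet(S_l)\to C^\bullet(S_{l-1})\oplus A^\bullet(B_l'')\to A^\bullet(B_l')\to0,
\end{equation}
where the last map sends $((\alpha,\beta,\gamma),b)$ to $(\beta-b)|_{B_l'}$. A partition of unity on $S_l$ gives a continuous linear right inverse $R$ of this map in each degree.

The restriction $C^j(S_l)\to C^j(S_{l-1})$ has dense image, since forms with compact support are dense. By (F2), we obtain the exact sequence
\begin{equation}\label{milnor}
0\to{\varprojlim}^1H^{j-1}(C^\bullet(S_l))\to H^j(C^\bullet(\Omega_\infty))\to\varprojlim H^j(C^\bullet(S_l))\to0.
\end{equation}

\begin{proposition}\label{prop onto}
For $j\geq q$ and $l\geq0$, the map $\iota:H^j(U^1,\mathcal F)\to H^j(C^\bullet(S_l))$ is surjective. Moreover, $V_0\cup p(S_l)$ is relatively compact in $U$.
\end{proposition}

\begin{proof}
By (\ref{mv}) and Lemma \ref{lem local}, all the restrictions $H^j(C^\bullet(S_{l+1}))\to H^j(C^\bullet(S_l))$ are surjective for $j\geq q$. Now use (\ref{milnor}) and (\ref{total}). The last assertion follows from the properness of $f$ on $\overline{U_0}$, and from Definition \ref{def convex}(1) applied to $\{|f|\leq1\}\setminus U_0$.
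\end{proof}

\subsection{Finiteness}

The compactness that we need comes from the base, in its usual form.

\begin{lemma}\label{lem compact}
Let $V\Subset U$ be open. There are a Fr\'echet space $\mathcal Z$ and a compact linear map $\kappa:\mathcal Z\to Z^j(A^\bullet(V))$ such that the classes of the elements of $\kappa(\mathcal Z)$ form the image of $H^j(U,\mathcal F)\to H^j(V,\mathcal F)$.
\end{lemma}

\begin{proof}
Let $\mathcal Z$ be the space of \v Cech $j$-cocycles of $\mathcal F$ for a countable Stein covering of $U$. Finitely many members of this covering have relatively compact open subsets that cover $\overline V$. Restriction of cochains to these subsets is compact, by Montel's theorem. Compose it with the \v Cech--Dolbeault map defined by a partition of unity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm stable}(b) and Theorem \ref{thm finite}]
Now $f=0$, so $U^1=U$. Let $j\geq q$, and write $H^j_l=H^j(C^\bullet(S_l))$ and $Z^j_l=Z^j(C^\bullet(S_l))$.

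First, $H^j_l$ is finite dimensional and Hausdorff. Choose $V\Subset U$ containing $V_0\cup p(S_l)$, and take $\kappa$ from Lemma \ref{lem compact}. By Proposition \ref{prop onto}, the map
$$\mathcal Z\oplus C^{j-1}(S_l)\to Z^j_l,\qquad(z,g)\mapsto\iota\kappa(z)+dg,$$
is surjective. By (F1), the coboundaries are closed and of finite codimension in $Z^j_l$.

Second, the surjection $H^j_l\to H^j_{l-1}$ is injective. By (\ref{mv}), its kernel is the image of the connecting map $Z^{j-1}(A^\bullet(B_l'))\to H^j_l$. For $j>q$, this map is zero by Lemma \ref{lem local}. For $j=q$, it is continuous, being induced by $dR$, and it vanishes on the restrictions of cocycles on $B_l''$. These are dense by Lemma \ref{lem local}, and $H^q_l$ is Hausdorff. So it is again zero.

Third, the restriction $Z^{q-1}_l\to Z^{q-1}_{l-1}$ has dense image. Let $g=(\alpha,\beta,\gamma)\in Z^{q-1}_{l-1}$. Choose cocycles $b_\nu\in A^{q-1}(B_l'')$ such that $e_\nu=(\beta-b_\nu)|_{B_l'}$ tends to $0$. By (\ref{mv}),
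$$g_\nu=(g,b_\nu)-Re_\nu$$
is an element of $C^{q-1}(S_l)$. Its restriction to $S_{l-1}$ tends to $g$, and $dg_\nu=-dRe_\nu$ tends to $0$ in $C^q(S_l)$. The map $d:C^{q-1}(S_l)\to C^q(S_l)$ has closed range. By the open mapping theorem, $dg_\nu=dg_\nu'$ for some sequence $g_\nu'\to0$ in $C^{q-1}(S_l)$. The cocycles $g_\nu-g_\nu'$ approximate $g$.

We now apply (\ref{milnor}). For $j>q$, its first term vanishes by the second step. For $j=q$, the first term is a quotient of $\varprojlim^1Z^{q-1}_l$, which vanishes by the third step and (F2). Together with (\ref{total}), this gives
$$H^j(U,\mathcal F)\simeq\varprojlim H^j_l\simeq H^j_0,$$
which is finite dimensional. Theorem \ref{thm finite} follows from parts (a) and (b) of Theorem \ref{thm stable}.
\end{proof}

\section{Proof of Theorem \ref{thm gaga}}\label{sec gaga}

Let $X$ and $Y$ be as in Theorem \ref{thm finite}. Let $\tilde X$ be the blow-up of $X$ along $Y$, with exceptional divisor $D$, and identify $X\setminus Y$ with $X^\circ=\tilde X\setminus D$. Put $L=O(D)$, with canonical section $s$. By Lemma \ref{lem finsler}, $L|_D$ is stably $(r-1)$-positive. We prove the following statement, which does not require projectivity.

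\begin{proposition}\label{prop mero}
Let $\mathcal G$ be a coherent analytic sheaf on $\tilde X$ and let $i\geq r$. For all large $m$, the map
\begin{equation}\label{res}
H^i(\tilde X,\mathcal G\otimes L^m)\to H^i(X^\circ,\mathcal G),\qquad c\mapsto c/s^m,
\end{equation}
is an isomorphism.
\end{proposition}

\begin{proof}[Proof of surjectivity]
Let $\pi:P\to\tilde X$ be the $\mathbb P^1$-bundle that compactifies the total space of $L$, and let $D_0$ be the copy of $D$ in the zero section. The normal bundle of $D_0$ is $L|_D\oplus L|_D$. So the exceptional divisor of the blow-up of $P$ along $D_0$ is $D\times\mathbb P^1$, with normal bundle $L|_D\boxtimes O(-1)$. The bundle $O_{\mathbb P^1}(-1)$ is stably $1$-positive, by Lemma \ref{lem finsler} for $\C^2$ over a point. Hence this normal bundle is stably $r$-positive. By Proposition \ref{prop divisor} and Theorem \ref{thm stable}(b),
\begin{equation}\label{aux}
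\dim H^{i+1}(P\setminus D_0,\pi^*\mathcal G)<\infty.
\end{equation}

Cover $P\setminus D_0$ by two open sets. The first, $P_\infty$, is the complement of the zero section in $P$, which is the total space of $L^{-1}$. The second, $P_0$, is the total space of $L|_{X^\circ}$. The projections of $P_\infty$, $P_0$, and $P_\times=P_\infty\cap P_0$ are locally products with $\C$ or $\C^*$. So $\pi^*\mathcal G$ has no higher direct images under them. Denote its direct images by $\mathcal S_\infty$, $\mathcal S_0$, and $\mathcal S_\times$. By Mayer--Vietoris, $R\Gamma(P\setminus D_0,\pi^*\mathcal G)$ is the cone, shifted by $-1$, of
\begin{equation}\label{cone}
R\Gamma(\tilde X,\mathcal S_\infty)\oplus R\Gamma(X^\circ,\mathcal S_0)\to R\Gamma(X^\circ,\mathcal S_\times).
\end{equation}

Let $w$ be a fiber coordinate of $L$ and let $m\geq1$. Taking the coefficient of $w^{-m}$ in the Laurent expansion exhibits $\mathcal G\otimes L^m$ as a direct summand of $\mathcal S_\infty$ and of $\mathcal S_\times$, and this coefficient vanishes on $\mathcal S_0$. Thus the restriction
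$$R\Gamma(\tilde X,\mathcal G\otimes L^m)\to R\Gamma(X^\circ,\mathcal G\otimes L^m)$$
is a direct summand of (\ref{cone}), and the projections for different $m$ are orthogonal. It follows that, for every $m_0$, the sum of local cohomology groups
$$\bigoplus_{m=1}^{m_0}H^{i+1}_D(\tilde X,\mathcal G\otimes L^m)$$
is a direct summand of the space in (\ref{aux}). So $H^{i+1}_D(\tilde X,\mathcal G\otimes L^m)=0$ for large $m$, and (\ref{res}) is surjective.
\end{proof}

\begin{proof}[Proof of injectivity]
By Theorem \ref{thm finite} and the first part, there are an integer $k\geq0$ and classes $e_1,\dots,e_n\in H^i(\tilde X,\mathcal G\otimes L^k)$ whose images form a basis of $H^i(X^\circ,\mathcal G)$. For $m\geq k$, put
$$Q_m=H^i(\tilde X,\mathcal G\otimes L^m)\big/\big\langle s^{m-k}e_1,\dots,s^{m-k}e_n\big\rangle.$$
It suffices to prove that $Q_m=0$ for large $m$.

\emph{Step 1: a stably convex family.} Let $W$ be the total space of $L^{-1}$, and let $\mathcal F$ be the pull-back of $\mathcal G$ to $W$. Define $f:W\to\C$ by $f(\xi)=\xi(s)$, and put $W_R=f^{-1}(\Delta_R)$.

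Let $M$ be the blow-up of $\tilde X\times\C$ along $D\times\{0\}$, and let $t$ be the coordinate on $\C$. The strict transform $D'$ of $D\times\C$ is isomorphic to $D\times\C$. Its complement is $W$, through $\xi=t/s$, and $f$ extends to the proper function $t$ on $M$. Near $D'$, the quotient $s/t$ is a holomorphic section of the pull-back of $L$ that defines $D'$. So the normal bundle of $D'$ is $L|_D\boxtimes O_\C$. It is stably $(r-1)$-positive, because $O_\C$ has a positively curved metric.

By Proposition \ref{prop divisor}, $(W_2,f)$ is stably $r$-convex. We may assume that $K$ contains the zero section $\tilde X\subset W$. We use the notation of Section \ref{subsec bumps}, with $U=W_2$ and $U^1=W_1$.

A section of $L^m$ is a function on $W$ that is homogeneous of degree $m$ on the fibers. So $c\in H^i(\tilde X,\mathcal G\otimes L^m)$ defines a class $\hat c\in H^i(W,\mathcal F)$, and $\widehat{sc}=f\hat c$.

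\emph{Step 2: extension in the parameter.} We claim that
\begin{equation}\label{extend}
H^i(W_1,\mathcal F)=H^i(W_2,\mathcal F)\big|_{W_1}+\sum_\nu O(\Delta_1)\,\hat e_\nu,
\end{equation}
where $O(\Delta_1)$ acts through $f$.

If $\mathbb A\subset\C^*$ is an open annulus, then $f^{-1}(\mathbb A)=X^\circ\times\mathbb A$. On this set $\mathcal F$ is the pull-back of $\mathcal G$, and $\hat e_\nu=t^k(e_\nu/s^k)$. The groups $H^i(X^\circ,\mathcal G)$ and $H^{i+1}(X^\circ,\mathcal G)$ are finite dimensional. Hence the \v Cech coboundaries for a countable Stein covering of $X^\circ$ are closed in these two degrees. The completed tensor product with the nuclear space $O(\mathbb A)$ preserves short exact sequences of Fr\'echet spaces (see \cite[Chapter IX]{Dem12}). Therefore
$$H^i(X^\circ\times\mathbb A,\mathcal F)=H^i(X^\circ,\mathcal G)\otimes O(\mathbb A)=\bigoplus_\nu O(\mathbb A)\,\hat e_\nu.$$

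Let $x\in H^i(W_1,\mathcal F)$, and write $x=\sum a_\nu\hat e_\nu$ over $\{1/2<|t|<1\}$. Split $a_\nu=a_\nu^++a_\nu^-$, with $a_\nu^+$ holomorphic on $\Delta_1$ and $a_\nu^-$ holomorphic on $\{|t|>1/2\}$. The class $x-\sum a_\nu^+\hat e_\nu$ on $W_1$ and the class $\sum a_\nu^-\hat e_\nu$ over $\{1/2<|t|<2\}$ agree on the overlap. By Mayer--Vietoris they come from a class on $W_2$. This proves (\ref{extend}).

\emph{Step 3: compactness.} Choose $V\Subset W_2$ containing $V_0\cup p(S_0)$, and take $\kappa$ from Lemma \ref{lem compact} in degree $i$. Represent $\hat e_\nu$ by a cocycle $\eta_\nu\in A^i(W_1)$. By Proposition \ref{prop onto} and (\ref{extend}), the continuous map
\begin{gather*}
\mathcal Z\oplus O(\Delta_1)^n\oplus C^{i-1}(S_0)\to Z^i(C^\bullet(S_0)),\\
(z,a,g)\mapsto\iota\kappa(z)+\sum_\nu\iota(a_\nu\eta_\nu)+dg,
\end{gather*}
is surjective. Its first term is compact. By (F1), the space
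$$Q=H^i(C^\bullet(S_0))\Big/\sum_\nu\iota\big(O(\Delta_1)\,\hat e_\nu\big)$$
is finite dimensional.

The projection $(\alpha,\beta,\gamma)\mapsto\alpha$ gives a map $H^i(C^\bullet(S_0))\to H^i(V_0,\mathcal F)$, and $V_0$ is a neighborhood of the zero section of $W$. The $m$-th Taylor coefficient along the fibers is a morphism from the restriction of $\mathcal F$ to the zero section, as a sheaf of germs, to $\mathcal G\otimes L^m$. It gives a map
$$H^i(V_0,\mathcal F)\to H^i(\tilde X,\mathcal G\otimes L^m).$$
This map sends $\hat c$ to $c$ if $c$ has degree $m$, and to $0$ if $c$ has another degree. For $m\geq k$ and $a\in O(\Delta_1)$, it sends $a\hat e_\nu$ to a scalar multiple of $s^{m-k}e_\nu$. We thus obtain linear maps
$$\bigoplus_{m\geq k}H^i(\tilde X,\mathcal G\otimes L^m)\longrightarrow Q\longrightarrow\prod_{m\geq k}Q_m$$
whose composite has image $\bigoplus_mQ_m$. Since $Q$ is finite dimensional, $Q_m=0$ for large $m$.
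\end{proof}

\begin{proof}[Proof of Theorem \ref{thm gaga}]
Now $\tilde X$ is projective. Extend $\mathcal F$ to an algebraic coherent sheaf $\mathcal G$ on $\tilde X$. Since $D$ is a Cartier divisor, the algebraic cohomology of the complement is
$$H^i(X^\circ,\mathcal F)=\varinjlim_mH^i(\tilde X,\mathcal G\otimes L^m),$$
with transition maps given by $s$. By Serre's theorem \cite{Ser56}, each group on the right equals its analytic counterpart. Proposition \ref{prop mero} identifies the limit with the analytic cohomology of $X^\circ$ for $i\geq r$.
\end{proof}

\section{A characterization of ampleness}

\begin{proof}[Proof of Corollary \ref{cor}]
The implication (1)$\Rightarrow$(2) is Lemma \ref{lem finsler}. The normal bundle of $Y$ in $X$ is $E$, so (2)$\Rightarrow$(3) follows from Proposition \ref{prop divisor} applied to the blow-up along $Y$. The implication (3)$\Rightarrow$(4) is Theorem \ref{thm stable}(b).

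Assume (4). Let $\mathcal G$ be a coherent sheaf on $Y$, and use the same letter for its pull-backs. The complement $X\setminus Y$ is the total space of $O_{P(E)}(1)$. Taylor expansion along its fibers gives an injection
$$\bigoplus_{m\geq0}H^i\big(P(E),O_{P(E)}(-m)\otimes\mathcal G\big)\hookrightarrow H^i(X\setminus Y,\mathcal G).$$
For $i\geq r$, the summands on the left therefore vanish for large $m$.

For $m\geq r$, the only nonzero direct image of $O_{P(E)}(-m)$ on $Y$ is $S^{m-r}E\otimes\det E$, in degree $r-1$. Hence
$$H^j\big(Y,S^{m-r}E\otimes\det E\otimes\mathcal G\big)=H^{j+r-1}\big(P(E),O_{P(E)}(-m)\otimes\mathcal G\big)=0$$
for $j\geq1$ and large $m$. Since $\mathcal G$ is arbitrary, $E$ is ample by the cohomological criterion \cite[Proposition 3.3]{Har66}.
\end{proof}

Kobayashi positivity of $E$ asks for a metric on $O_{P(E)}(-1)$ whose curvature has $r-1$ negative directions along the fibers and $\dim Y$ positive directions (see \cite[Section 2]{Wu21}). By \cite{LW26}, ampleness does not provide such a metric. Condition (2) of Corollary \ref{cor} replaces the $r-1$ negative directions by $r-1$ auxiliary complex variables, and in this form the equivalence with ampleness holds.

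\end{document}
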